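\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{q}{Question}

\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
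\newcommand{\Th}{\Theta}
\newcommand{\bt}{b^{(2)}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[$\ell^2$-Betti numbers of the Torelli group for $\out(F_n)$]{The $\ell^2$-Betti numbers of the Torelli group for $\out(F_n)$ and of its Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute all $\ell^2$-Betti numbers of the Torelli subgroup of $\out(F_n)$, and of every term of its Johnson filtration. For $n\geq 3$ they are infinite in dimension $2n-4$, the cohomological dimension, and zero in every other dimension. The same holds for $\aut(F_n)$, with $2n-3$ in place of $2n-4$. The proof combines the topology of complexes of free splittings with a theorem on injective modules over crossed products of nilpotent groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$, with lower central series $F_n=\gamma_1F_n>\gamma_2F_n>\cdots$. The automorphisms acting trivially on $F_n/\gamma_{k+1}F_n$ form a normal subgroup $\K_n(k)$ of $\aut(F_n)$, whose image in $\out(F_n)$ we write $\T_n(k)$. The group $\T_n=\T_n(1)$ is the \emph{Torelli group}, and
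\[ \T_n=\T_n(1)\geq\T_n(2)\geq\T_n(3)\geq\cdots \]
is its \emph{Johnson filtration}, also named after Andreadakis. The group $\K_n=\K_n(1)$ is often called $\mathrm{IA}_n$. We write $\bt_j$ for the $j$th $\ell^2$-Betti number.

\begin{main}
Let $n\geq 3$ and $k\geq 1$, and let $\La$ be any group with $\T_n(k)\leq\La\leq\T_n$.
\begin{enumerate}
\item $\bt_j(\La)=0$ for all $j\neq 2n-4$.
\item $\bt_{2n-4}(\La)=\infty$.
\item Both statements hold for $\K_n(k)\leq\La\leq\K_n$, with $2n-3$ in place of $2n-4$.
\end{enumerate}
\end{main}

The substance of the theorem is the vanishing below dimension $2n-4$. Vanishing in an initial range passes from a normal subgroup to the whole group \cite[Theorem 7.2]{lueck}, and $\out(F_n)$ has virtual cohomological dimension $2n-3$ \cite{cv}. So any subgroup of $\out(F_n)$ that contains a term of the Johnson filtration, such as the preimage of an arbitrary subgroup of $\gl_n(\Z)$, has $\bt_j=0$ unless $j$ is $2n-4$ or $2n-3$.

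\p{Historical background.} Smillie--Vogtmann computed the rational Euler characteristic of $\out(F_n)$ for many $n$ \cite{sv}, and Borinsky--Vogtmann proved that it is always negative \cite{bv}. Since that of $\gl_n(\Z)$ is zero for $n\geq3$, the total homology of $\T_n$ is infinite dimensional. This argument gives no information about individual dimensions. Bestvina--Bux--Margalit proved that $\T_n$ has cohomological dimension $2n-4$, and that $H_{2n-4}(\T_n,\Z)$ has infinite rank \cite{bbm}. The main theorem says that, with $\ell^2$ coefficients, the top dimension carries all of the homology, and that this persists throughout the Johnson filtration.

The closest earlier result is due to Gaboriau--No\^us, who used \cite{bbm} to show that $\bt_{2n-4}(\T_n)$ and $\bt_{2n-3}(\K_n)$ are nonzero \cite{gn}. They also raised the question of concentration in the top dimension for $\out(F_n)$. McCammond--Meier proved such concentration for the pure symmetric automorphism group, a subgroup of $\K_n$ \cite{mm}. Gaboriau--Guerch--Horbez proved vanishing in about half of the dimensions for the outer automorphism group of a free Coxeter group \cite{ggh}.

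\p{Large product subgroups.} The number $2n-4$ is visible in the automorphisms that fix $x_1$ and $x_2$ and send $x_i$ to $u_ix_iv_i$ for $i\geq 3$, where $u_i,v_i\in\gamma_{k+1}\gen{x_1,x_2}$. They give a product of $2n-4$ free groups in $\T_n(k)$. More generally, free factors of rank at least two give product subgroups at every level of the filtration, and these drive an induction on the rank.

Free factors $\gen a$ of rank one are the difficulty. A standard way to prove $\ell^2$-vanishing is to discard cells whose stabilizers have infinite center, as in \cite{dl,mm,ggh}. Here the central elements would be \emph{twists}, which conjugate part of a basis by $a$. No nontrivial twist lies in $\T_n(2)$. Even for $\T_n$, the induction leads to subgroups from which the twists are missing.

We get around this by regarding the $\ell^2$-homology of a deep term as a module over a crossed product of a skew field with a nilpotent group, and testing it against the injective hull $I$ of a simple module. Twists do act on $I$. We show that any two twists with fixed vectors in $I$ commute to first order (Theorem~\ref{thm:commute}). Hence these twists all respect one direct sum decomposition in homology, and every cell that does not respect it can be discarded. What remains is highly connected, whatever the decomposition (Proposition~\ref{prop:good}).

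Theorem~\ref{thm:commute} is analogous to the involutivity of characteristic varieties \cite{gabber}, and to results of Brookes--Groves on crossed products of abelian groups \cite{brookes}. The passage from local to global in Section~\ref{section:good} was suggested by the work of Dymara--Januszkiewicz on thick buildings \cite{dj}. We do not use these results.

\begin{q}
Does the main theorem hold for the terms of the lower central series and of the derived series of $\T_n$?
\end{q}

\p{Mapping class groups.} The $\ell^2$-homology of the mapping class group of a closed surface of genus $g\geq2$ is concentrated in dimension $3g-3$, by theorems of Gromov and McMullen \cite{gromov,mcmullen}. That proof uses the K\"ahler geometry of Teichm\"uller space. Ours is combinatorial and algebraic.

\p{Automorphisms and outer automorphisms.} The induction requires fiber products of $m$ copies of $\aut(F_n)$ over $\out(F_n)$. We prove the theorem for all $m\geq0$, with critical dimension $2n-4+m$ (Theorems~\ref{thm:vanishing} and~\ref{thm:top}). The main theorem consists of the cases $m=0$ and $m=1$.

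\section{Depth}
\label{section:depth}

This section collects the properties of $\ell^2$-homology that we need, and introduces the groups that occur in the induction. All chain complexes are bounded and have coefficients in $\C$. A chain complex \emph{starts in degree $d$} if its homology vanishes in all degrees less than $d$; the homology in degree $d$ is allowed to vanish too. We write $\ad(g)$ for conjugation by $g$, and $[g,h]=ghg^{-1}h^{-1}$.

\subsection{The Linnell skew field}
Let $\La$ be a countable group that is residually torsion-free nilpotent. It has unique roots and is locally indicable. Let $\U(\La)$ be the algebra of operators affiliated to its von Neumann algebra, and let $\D(\La)$ be the division closure of $\C\La$ in $\U(\La)$. Then $\D(\La)$ is a skew field \cite{linnell,jl}, and
\[ \bt_j(\La)=\dim_{\D(\La)}H_j(\La,\D(\La)). \]
For $J\leq\La$ we have $\D(J)\subset\D(\La)$. If $J$ is normal, the subring generated by $\D(J)$ and $\La$ is the crossed product $\bigoplus_{gJ\in\La/J}\D(J)g$. See \cite[Chapters 8 and 10]{lueck}.

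For a chain complex $C$ of $\C\La$-modules, set
\[ \dep(\La,C)=\inf\{j:\Tor_j^{\C\La}(\D(\La),C)\neq0\}. \]
We write $\dep(\La)$ for $\dep(\La,\C)$. This is the least $j$ with $\bt_j(\La)\neq0$.\begin{lem}\label{lem:rules}
Depth is invariant under quasi-isomorphism, and has the following properties.
\begin{enumerate}
\item If $C$ has a finite filtration, its depth is at least the minimum of the depths of the graded pieces. The same holds for arbitrary direct sums.
\item The depth of a complex induced from a subgroup is its depth over that subgroup.
\item If $N$ is normal in $\La$, then $\dep(\La,C)\geq\dep(N,C)$. If moreover $N$ acts trivially on $C$, and $C$ starts in degree $d$, then $\dep(\La,C)\geq d+\dep(N)$.
\item A product of $m$ infinite groups has depth at least $m$.
\end{enumerate}
\end{lem}

\begin{proof}
An extension of skew fields is faithfully flat. So the first three parts follow from the long exact sequence, Shapiro's lemma and the Hochschild--Serre spectral sequence. The last is the K\"unneth formula \cite[Theorem 6.54]{lueck}.
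\end{proof}

\subsection{The groups}
Let $F$ be free of finite rank $h$. A \emph{free factor system} is a set $\A=\{[A_1],\dots,[A_p]\}$ of conjugacy classes of nontrivial subgroups with $F=A_1*\cdots*A_p*F_r$. We allow $\A=\emptyset$ and $\A=\{[F]\}$, and call $\A$ \emph{proper} if $\A\neq\{[F]\}$. Systems are ordered by containment up to conjugacy. The number $r$ is the \emph{corank}. Put
\[ \rho(\A)=\sum_i(2\rk A_i-1),\qquad d(\A)=2r+p-3, \]
so that $\rho(\A)+d(\A)=2h-3$. The function $\rho$ is strictly increasing.

Suppose that $h\geq2$. Let $\K(F,k)$ be the kernel of $\aut(F)\to\aut(F/\gamma_{k+1}F)$. Let $\Ga(F,m)$ be the group of tuples $(\phi;\phi_1,\dots,\phi_m)$, where $\phi\in\out(F)$ and each $\phi_i\in\aut(F)$ represents $\phi$. There is an exact sequence
\[ 1\to F^m\to\Ga(F,m)\to\out(F)\to1, \]
through which $\Ga(F,m)$ acts on anything that $\out(F)$ acts on. The normal subgroup $\Ga_k(F,m)$ consists of the tuples in which all $\phi_i$ lie in $\K(F,k)$, and $\phi$ lies in its image. The subgroup $\Ga(F,m,\A)$ consists of those for which, for each $i$, some representative of $\phi$ is the identity on $A_i$. Their intersection is written $\Ga_k(F,m,\A)$. The groups $\K_h$ and $\T_h$ are residually torsion-free nilpotent \cite{andreadakis,bl}, and hence so is $\Ga_1(F,m)$.

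\section{Complexes of splittings}
\label{section:splittings}

\subsection{Splittings with legs}
Let $F$ be free of rank $h\geq0$, and let $L$ be a free $F$-set with $m$ orbits, where $2h-2+m>0$. A \emph{splitting} of $(F,L)$ is a cocompact simplicial $F$-tree with trivial edge stabilizers and no vertices of valence two, together with an equivariant identification of its set of leaves with $L$. We consider splittings up to isomorphism. They have no nontrivial automorphisms. An edge is \emph{inner} if it contains no leaf, and the \emph{degree} of a splitting is its number of orbits of inner edges. There is one splitting of degree zero. When $L=\emptyset$ it is a point, and the others are the usual free splittings of $F$. In general, splittings correspond to sphere systems in a connected sum of $h$ copies of $S^1\times S^2$ with $m$ balls removed \cite{hatcher}.

A splitting is \emph{relative to $\A$} if each $A_i$ fixes a vertex. Let $C(F,m,\A)$ be the chain complex spanned by these splittings. Each is oriented by ordering its orbits of inner edges, and the differential is the alternating sum of the collapses of these orbits. Let $C^\circ(h,m)$ be the quotient of $C(F,m,\emptyset)$ spanned by the splittings on which $F$ acts freely.

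Up to a shift by one, $C(F,0,\A)$ is the augmented chain complex of the relative free splitting complex. We use the following theorem. The case $\A=\emptyset$ of the first statement is due to Hatcher \cite{hatcher}, and the rest to Br\"uck--Gupta \cite[Theorems B and C]{bg}.

\begin{thm}\label{thm:bg}
Let $h\geq2$. The free splitting complex of $F$ relative to any proper free factor system is contractible. The complex of free splittings that have a nontrivial vertex stabilizer is homotopy equivalent to the poset of nonempty proper free factor systems.
\end{thm}

\begin{lem}\label{lem:leg}
Let $C_m$ denote either $C(F,m,\A)$ or $C^\circ(h,m)$, with $2h-2+m>0$. If $m=0$, then $C_{m+1}$ is quasi-isomorphic to $C_m$. If $m>0$, it is quasi-isomorphic to a direct sum of copies of $C_m$, shifted up by one.
\end{lem}

\begin{proof}
Delete the last orbit of leaves, with the edges that contain them, and erase vertices of valence two. This identifies a generator of $C_{m+1}$ with a generator $\Si$ of $C_m$ together with a cell of $\Si$ other than a leaf, namely the cell to which a chosen new leaf was attached. So $C_{m+1}$ is the total complex of $\bigoplus_\Si C_*(\Si,L)$, where collapses act by the induced maps of cellular chains. Since $\Si$ is a tree, the homology of $(\Si,L)$ is $\C$ in degree $0$ if $m=0$, and is $\ker(\C L\to\C)$ in degree $1$ otherwise. Collapses induce the identity on these groups.
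\end{proof}

\begin{lem}\label{lem:pieces}
Let $m\geq1$. If $F$ is trivial, $C(F,m,\emptyset)$ starts in degree $m-3$. If $F$ is nontrivial, then $C(F,m,\{[F]\})$ starts in degree $m-1$, and $C(F,m,\A)$ is acyclic for proper $\A$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:leg}, the first two statements reduce to the trivial cases $m=3$ and $m=1$. For $h\geq2$ the third reduces to Theorem~\ref{thm:bg}. For $h=1$ it reduces to $m=1$, where there are two splittings and one collapses to the other.
\end{proof}

\subsection{Frames}
Let $h\geq2$, and let $\A$ be nonempty and proper, with $A_1$ of maximal rank. Let $\Si$ be a free splitting of $F$ relative to $\A$. The vertices in the orbit of the fixed point of $A_1$ are called \emph{pins}. A \emph{branch} is the closure of a component of the complement of the pins. The \emph{frame} of $\Si$ is the splitting $\Th$ obtained by collapsing all edges that contain no pin. A branch of $\Th$ is either an edge joining two pins or the star of a vertex.

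For an orbit $\beta$ of branches, let $m_\beta$ be the number of orbits of half-edges at pins that lie in $\beta$. We say that $\beta$ has \emph{type $0$} if its stabilizers are trivial, in which case $m_\beta\geq2$, and \emph{type $1$} if they are conjugates of some $A_i$. Let $C_\Th$ be the complex spanned by the splittings relative to $\A$ that have frame $\Th$. Its differential collapses only edges that contain no pin.

\begin{lem}\label{lem:frame}
The complex $C_\Th$ is acyclic unless every orbit of branches has type $0$ or $1$. In that case it starts in degree
\[ \sum_{\text{\rm type }0}(2m_\beta-3)+\sum_{\text{\rm type }1}(2m_\beta-1). \]
\end{lem}

\begin{proof}
To refine $\Th$ at the orbit of a vertex $w$ is to choose a splitting of $(F_w,L_w)$, where $F_w$ is the stabilizer and $L_w$ is the set of edges at $w$. So $C_\Th$ is a tensor product over the orbits $\beta$. A star contributes $C(F_w,m_\beta,\A_w)$ shifted up by $m_\beta$, where $\A_w$ is the induced system. A single edge contributes $\C$ in degree $1=2m_\beta-3$. Now apply Lemma~\ref{lem:pieces}.
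\end{proof}

\section{Vanishing}
\label{section:vanishing}

We now prove the vanishing part of the main theorem, assuming two propositions. The first is the heart of the matter, and occupies Sections~\ref{section:twists} and~\ref{section:good}.

Call a splitting \emph{small} if the stabilizers of its pins are cyclic, and \emph{large} otherwise. Let $Y(\A)$ be the quotient of $C(F,0,\A)$ spanned by the small splittings. It is zero unless all of the $A_i$ have rank one.

\begin{prop}\label{prop:small}
Let $h\geq2$, and let $\A$ be a nonempty system of factors of rank one. Then for all $k\geq1$ and $m\geq0$,
\[ \dep(\Ga_k(F,m,\A),Y(\A))\geq d(\A)+1+m. \]
\end{prop}

The second is proved in the appendix.

\begin{prop}\label{prop:ffs}
For $h\geq2$, the reduced homology of the poset of nonempty proper free factor systems of $F$ vanishes below degree $2h-3$.
\end{prop}

\subsection{The induction}

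\begin{prop}\label{prop:relative}
Let $h\geq2$ and $\A\neq\emptyset$. Then $\dep(\Ga_k(F,m,\A))\geq d(\A)+m$ for all $k\geq1$ and $m\geq0$.
\end{prop}

\begin{proof}
Write $\La=\Ga_k(F,m,\A)$. We use induction on $h$, for all $k$, $m$ and $\A$ at once. If $\A=\{[F]\}$, then $\La=(\gamma_kF)^m$ and $d(\A)=-2$, so Lemma~\ref{lem:rules}(4) applies. Assume that $\A$ is proper.

By Theorem~\ref{thm:bg}, the complex spanned by the splittings of positive degree is quasi-isomorphic to $\C$ in degree $1$. We must show that it has depth at least $d(\A)+1+m$. The large splittings span a subcomplex, and Proposition~\ref{prop:small} handles the quotient.

For a large splitting, let $v$ be the pin fixed by $A_1$, let $B$ be its stabilizer, and let $m'=\sum m_\beta$. We have $2\leq\rk B<h$. Collapsing an edge that contains a pin strictly increases $3\rk B+m'$, and other collapses preserve the frame. So the large subcomplex has a finite filtration whose graded pieces are sums of the $C_\Th$. By Lemma~\ref{lem:rules}, it suffices to bound the depth of each $C_\Th$ over the stabilizer $\La_\Th$. We may assume that all branches have type $0$ or $1$. Let $\A'$ be the system induced on $B$. Counting ranks gives
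\begin{equation}\label{eq:count}
d(\A)=d(\A')+\sum_{\text{type }0}(2m_\beta-2)+\sum_{\text{type }1}(2m_\beta-1).
\end{equation}

The outer automorphisms that preserve $\Th$ and act trivially on $F\backslash\Th$ form a direct product, with one factor for each vertex of the quotient. The factor for $v$ is $\Ga(B,m')$ \cite[Proposition 4.2]{levitt}. Explicitly, let $e_1,\dots,e_{m'}$ represent the $B$-orbits of edges at $v$. The element $(\psi;\psi_1,\dots,\psi_{m'})$ has representatives $\hat\psi_i\in\aut(F)$ such that $\hat\psi_i$ restricts to $\psi_i$ on $B$, and fixes pointwise the branch containing $e_i$ in any refinement of $\Th$ with frame $\Th$. If $\psi_i=\ad(b_i)\psi_1$, then $\hat\psi_i=\ad(b_i)\hat\psi_1$, and $F$ is generated by $B$ and elements $x$ satisfying
\begin{equation}\label{eq:extend}
\hat\psi_1(x)=b_i^{-1}xb_j\quad\text{for some }i,j.
\end{equation}
These are the $x$ for which $xe_j$ lies in the branch containing $e_i$.

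Let $\Delta\leq\Ga(F,m,\A)$ be the preimage of $\Ga(B,m',\A')$. Then $N=\La\cap\Delta$ is normal in both $\Delta$ and $\La_\Th$, and acts trivially on $C_\Th$. We claim that
\begin{equation}\label{eq:N}
\dep(N)\geq d(\A')+m'+m.
\end{equation}
Refine $\Th$ inside its branches so that only the pins have nontrivial stabilizers, and then collapse the preimage of a maximal tree of the quotient. The resulting tree $\Th'$ has one orbit of vertices. The group $\Delta$ acts on $(\Th')^m$, using $\phi_l$ in the $l$th coordinate, and it inverts no edges. Up to the action of $F^m\leq\Delta$, a $j$-cell has $m-j$ coordinates equal to $v$, and each other coordinate is an edge from the branch containing some $e_i$. For an element of its stabilizer, $\phi_l=\hat\psi_i$ in a coordinate of the second kind. In a coordinate of the first kind, $\phi_l=\ad(b)\hat\psi_1$ with $b\in B$ arbitrary. Thus restriction to $B$ identifies the stabilizer in $\Delta$ with $\Ga(B,m'+m-j,\A')$.

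The inner automorphisms in $\K(B,k+1)$ are those by elements of $\gamma_{k+1}B$, since a nonabelian free Lie ring has trivial center. So \eqref{eq:extend} shows that the stabilizer in $N$ contains the normal subgroup $\Ga_{k+1}(B,m'+m-j,\A')$. By induction it has depth at least $d(\A')+m'+m-j$. Applying Lemma~\ref{lem:rules} to the cellular chains of $(\Th')^m$ gives \eqref{eq:N}.

Lemmas~\ref{lem:rules}(3) and~\ref{lem:frame}, together with \eqref{eq:N} and \eqref{eq:count}, now give
\begin{align*}
\dep(\La_\Th,C_\Th)&\geq d(\A')+m+\sum_{\text{type }0}(3m_\beta-3)+\sum_{\text{type }1}(3m_\beta-1)\\
&=d(\A)+m+\sum_{\text{type }0}(m_\beta-1)+\sum_{\text{type }1}m_\beta.
\end{align*}
There is at least one branch, so this is at least $d(\A)+m+1$.
\end{proof}

\subsection{Removing the free factor system}

\begin{thm}\label{thm:vanishing}
For $n\geq2$, $k\geq1$ and $m\geq0$, we have $\bt_j(\Ga_k(F_n,m))=0$ for $j<2n-4+m$.
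\end{thm}

\begin{proof}
The poset of nonempty free factor systems of $F_n$ has a largest element, so its chain complex is quasi-isomorphic to $\C$. Filter this complex by the value of $\rho$ at the top of a chain. The graded pieces are sums of the complexes $E(\A)$ spanned by the chains with top $\A$.

The interval $[\emptyset,\A]$ is the product of the posets of all free factor systems of the $A_i$. Shifted up by one, $E(\A)$ is the chain complex of this interval modulo the chains that miss an endpoint. By the Eilenberg--Zilber theorem, it is equivalent to the tensor product of the corresponding complexes for the $A_i$. The factor for $A_i$ starts in degree $2\rk A_i-1$. This is clear in rank one, and is Proposition~\ref{prop:ffs} otherwise. So $E(\A)$ starts in degree $\rho(\A)-1$.

The group $\Ga_k(F_n,m,\A)$ is normal in the stabilizer of $\A$ and acts trivially on $E(\A)$. By Proposition~\ref{prop:relative} and Lemma~\ref{lem:rules}, each graded piece has depth at least $\rho(\A)-1+d(\A)+m=2n-4+m$.
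\end{proof}

\section{Twists and injective modules}
\label{section:twists}

In this section we reduce Proposition~\ref{prop:small} to a statement about ordinary homology.

\subsection{Fixed vectors}
Let $P$ be a group with a filtration $P=P_1\geq P_2\geq\cdots$ such that $[P_i,P_j]\leq P_{i+j}$, the intersection of the $P_i$ is trivial, and each $P_i/P_{i+1}$ is free abelian of finite rank. Fix $k\geq2$ and let $\D=\D(P_k)$. For $P_k\leq L\leq P$, let $R_L$ be the subring of $\D(P)$ generated by $\D$ and $L$. It is a domain. As a crossed product of a skew field with the polycyclic group $L/P_k$, it is Noetherian \cite[Theorem 1.5.12]{mr}. Write $R=R_P$. All modules are left modules.

Call $t\in P\setminus P_2$ \emph{regular} if, for all conjugates $s,s'$ of $t$ and all $i$,
\[ s^{-1}s'\in P_i\setminus P_{i+1}\quad\Longrightarrow\quad[s,s']\notin P_{i+2}. \]

\begin{thm}\label{thm:commute}
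Let $I$ be the injective hull of a simple $R$-module, and let $t,t'\in P\setminus P_2$, with $t$ regular. If each of $t$ and $t'$ fixes a nonzero vector of $I$, then $[t,t']\in P_3$.
\end{thm}

\begin{proof}
Say that two modules are \emph{disjoint} if they have no common simple subquotient. Disjointness of direct sums can be checked on the summands. If the modules $M^d$ are pairwise disjoint, then every submodule $M$ of $\bigoplus M^d$ is the sum of the $M\cap M^d$. Indeed, the projection of $M$ to $M^d$, modulo $M\cap M^d$, is also a subquotient of the sum of the other summands.

For $s\in P\setminus P_2$ and $1\leq i\leq k$, put
\[ X_i(s)=R_L/R_L(s-1),\qquad\text{where }L=P_i\gen s. \]
If $i<k$, then $L'=P_{i+1}\gen s$ is normal in $L$, and as an $R_{L'}$-module
\begin{equation}\label{eq:restrict}
X_i(s)=\bigoplus_{g\in L/L'}gX_{i+1}(s),\qquad gX_{i+1}(s)\cong X_{i+1}(gsg^{-1}).
\end{equation}
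Consider the following statements, in which $s$ is any conjugate of $t$.
\begin{itemize}
\item[$(\mathrm A_i)$] If $s'\in sP_i$ is conjugate to $s$ in $P$, but not by an element of $P_i$, then $X_i(s)$ and $X_i(s')$ are disjoint.
\item[$(\mathrm B_i)$] If $s'\in sP_i\setminus P_2$ and $[s,s']\notin P_{i+2}$, then $X_i(s)$ and $X_i(s')$ are disjoint.
\end{itemize}

\emph{Proof of $(\mathrm A_k)$.} Both modules are one dimensional over $\D$, hence simple. An isomorphism between them gives a nonzero $x\in\D$ with $s'xs^{-1}=x$. By uniqueness of polar decomposition, the unitary part of $x$ satisfies the same equation. Its Fourier coefficients form a nonzero $\ell^2$ function on $P_k$ that is invariant under $g\mapsto s'gs^{-1}$. This map therefore has a finite orbit, so $(s')^e=gs^eg^{-1}$ for some $g\in P_k$ and $e>0$. Uniqueness of roots gives $s'=gsg^{-1}$, a contradiction.

\emph{$(\mathrm A_{i+1})$ implies $(\mathrm B_i)$.} The map $g\mapsto[s,g]$ is a homomorphism $L\to P_{i+1}/P_{i+2}$ that is nonzero on $s'$. Composing with a suitable functional, we obtain an epimorphism $\theta:L\to\Z$ with $\theta(s')\neq0$ that kills $P_{i+1}$ and the centralizer of $s$ in $L$. Let $X^d$ be the sum of the terms of \eqref{eq:restrict} with $\theta(g)=d$. If $gsg^{-1}$ and $g'sg'^{-1}$ are conjugate by an element of $P_{i+1}$, then $\theta(g)=\theta(g')$. So the $X^d$ are pairwise disjoint over $R_{L'}$, and every $R_L$-submodule of $X_i(s)$ is graded. Since $L$ permutes the degrees transitively, a nonzero subquotient of $X_i(s)$ is an infinite direct sum of nonzero $R_{\ker\theta}$-modules. On the other hand, $X_i(s')$ is generated by $|\theta(s')|$ elements over the Noetherian ring $R_{\ker\theta}$, and so it has no such subquotient.

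\emph{$(\mathrm A_{i+1})$ and $(\mathrm B_i)$ imply $(\mathrm A_i)$.} If $s'\notin sP_{i+1}$, use regularity and $(\mathrm B_i)$. Otherwise, decompose both modules by \eqref{eq:restrict}, with coset representatives in $P_i$, and apply $(\mathrm A_{i+1})$ to the summands.

By descending induction, $(\mathrm B_1)$ holds. Now a nonzero vector of $I$ fixed by $t$ generates a quotient of $X_1(t)$, and this quotient contains the simple submodule of $I$. The same is true of $t'$. So $X_1(t)$ and $X_1(t')$ are not disjoint, and $[t,t']\in P_3$.
\end{proof}

\subsection{Twists}
For the rest of the section, let $\A=\{[\gen{a_1}],\dots,[\gen{a_p}]\}$, $a=a_1$, and $P=\Ga_1(F,m,\A)$.

Put $\hat F=F*\gen{y_1,\dots,y_m}$. Let $\hat P\leq\K(\hat F,1)$ consist of the automorphisms that send each $y_j$ to $g_jy_jg_j^{-1}$ with $g_j\in F$, and restrict on $F$ to an element $\psi\in\K(F,1)$ that fixes $a$ and the conjugacy class of each $a_i$. The formula $\phi_j=\ad(g_j)^{-1}\psi$ defines an epimorphism $\hat P\to P$, whose kernel is the central subgroup generated by $\ad(a)$.

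Let $P_i$ be the image of $\hat P_i=\hat P\cap\K(\hat F,i)$. The quotients $\hat P_i/\hat P_{i+1}$ are free abelian of finite rank \cite{andreadakis}. The element $\ad(a)$ is primitive in $\hat P/\hat P_2$, because its image $x\mapsto a\wedge x$ in $\Hom(H_1\hat F,\bigwedge^2H_1\hat F)$ is primitive. So $\hat P_i\to P_i$ is an isomorphism for $i\geq2$, and $P$ satisfies the hypotheses of the previous subsection. We also have
\begin{equation}\label{eq:sandwich}
(\gamma_kF)^m\leq P_k\leq\Ga_k(F,m,\A).
\end{equation}

A \emph{twist} is an element of $\hat P$ which, in some basis of $\hat F$ containing $a$, conjugates some basis elements by $a$ and fixes the others. It comes with an idempotent $\pi$ of $H_1(\hat F,\R)/\R a$, the projection onto the span of the conjugated elements along the span of the fixed ones. If $\pi\neq0,1$, the image of the twist in $P$ is not in $P_2$.

\begin{lem}\label{lem:twist}
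The image in $P$ of a twist with $\pi\neq0,1$ is regular. If the images of two twists commute modulo $P_3$, then their idempotents commute.
\end{lem}

\begin{proof}
Since $\hat P_i\cong P_i$ for $i\geq2$, we may work in $\hat P$. Take a basis $a,x_1,x_2,\dots$ adapted to the twist $t$, and let $\epsilon_j$ be $1$ if $x_j$ is conjugated and $0$ otherwise. Embed $\hat F$ in the algebra $\Q\langle\!\langle\alpha,X_1,X_2,\dots\rangle\!\rangle$ by $a\mapsto e^\alpha$ and $x_j\mapsto e^{X_j}$. Let $\mathfrak g_d$ be the space of derivations that kill $\alpha$ and raise degree by $d$. Then $\hat P$ embeds in the group $\exp(\prod_{d\geq1}\mathfrak g_d)$. By Magnus's theorem on dimension subgroups, an element lies in $\hat P_i\setminus\hat P_{i+1}$ exactly when the leading term of its logarithm has degree $i$. We have $t=\exp\tau$, where $\tau(X_j)=\epsilon_j[\alpha,X_j]$.

Fix $j$ and $j_1,\dots,j_l$. Consider the derivations that kill all generators but $X_j$, and send $X_j$ to a combination of monomials $\alpha^{e_0}X_{j_1}\alpha^{e_1}\cdots X_{j_l}\alpha^{e_l}$. If we identify such a monomial with the commutative monomial $u_0^{e_0}\cdots u_l^{e_l}$, then $[\tau,\cdot\,]$ is multiplication by
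\[ \sum_{i=1}^l\epsilon_{j_i}(u_{i-1}-u_i)-\epsilon_j(u_0-u_l), \]
and so is zero or injective. As $\bigoplus\mathfrak g_d$ is the direct sum of its subspaces of this form, $[\tau,[\tau,\xi]]=0$ implies $[\tau,\xi]=0$.

To prove regularity, we may take $s=t$ and $s'=gtg^{-1}\neq t$. Let $\xi$ be the leading term of $\log g$. If $[\tau,\xi]=0$, replace $g$ by $g\exp(-\xi)$. This does not change $s'$ and raises the degree of the leading term. Since $s'\neq t$, after finitely many steps we have $[\tau,\xi]\neq0$. Then, up to sign, the leading terms for $s^{-1}s'$ and $[s,s']$ are $[\tau,\xi]$ and $[\tau,[\tau,\xi]]\neq0$, as required.

For the second statement, the leading term of a twist with idempotent $\pi$ is $X\mapsto[\alpha,\pi X]$. The bracket of two such derivations is $X\mapsto[\alpha,[\alpha,(\pi\pi'-\pi'\pi)X]]$, which vanishes only if $\pi\pi'=\pi'\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}
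Let $V$ be the quotient of $H_1(F,\R)$ by the span of $a_1,\dots,a_p$. In a small splitting $\Si$, the set of pins is $F/\gen a$, so each pin $x$ has a class $[x]\in V$. The quotient graph of groups is a wedge, at the image of the pins, of one subgraph for each orbit $\beta$ of branches. Accordingly, $F$ is the free product of $\gen a$ with subgroups $F_\beta$, and $V=\bigoplus V_\beta$. Here $V_\beta$ is the image of $F_\beta$. It is spanned by the differences $[x]-[x']$, for pins $x,x'$ in one branch of $\beta$. Let $\pi_\beta$ be the projection onto $V_\beta$ in this decomposition.

Let $\B$ be a Boolean algebra of commuting idempotents of $V$, containing $0$ and $1$. We call $\Si$ \emph{good} if every $\pi_\beta$ lies in $\B$, and \emph{bad} otherwise. This depends only on the frame. Collapsing refines the decomposition of $V$, so the bad splittings span a subcomplex of $Y(\A)$. Let $Y(\A,\B)$ be the quotient. We prove the following in Section~\ref{section:good}.

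\begin{prop}\label{prop:good}
For every $\B$, the complex $Y(\A,\B)$ starts in degree $d(\A)+1=2r+p-2$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
By \eqref{eq:sandwich} and Lemma~\ref{lem:rules}(3), it suffices to bound the depth of $Y=Y(\A)$ over $P_k$, for $k\geq2$. Since $R=\D\otimes_{\C P_k}\C P$, the groups in question are the $R$-modules $\Tor_j^{\C P}(R,Y)$. For an injective $R$-module $I$,
\[ \Hom_R(\Tor_j^{\C P}(R,Y),I)=\Ext^j_{\C P}(Y,I). \]
Every nonzero module maps nontrivially to the injective hull of a simple module. So we fix such a hull $I$, and show that the right side vanishes for $j<d(\A)+1+m$.

Let $\Si$ be small, and let $S$ be a set of orbits of branches. Let $\psi_S\in\aut(F)$ fix $a$, conjugate $F_\beta$ by $a$ for $\beta\in S$, and fix the other $F_\beta$. Each choice of $g_1,\dots,g_m\in\{1,a\}$ extends $\psi_S$ to a twist. We call the images of these twists in $P$ the \emph{lifts} of $\psi_S$. Their idempotents all induce $\pi_S=\sum_{\beta\in S}\pi_\beta$ on $V$.

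Consider all $\pi_S$, for all $\Si$ and $S$, such that some lift of $\psi_S$ fixes a nonzero vector of $I$. By Theorem~\ref{thm:commute} and Lemma~\ref{lem:twist}, these idempotents commute. Let $\B$ be the Boolean algebra that they generate. As $P$ acts trivially on $V$, it preserves the set of bad splittings.

\emph{The bad splittings contribute nothing.} Let $\Si$ be bad, and choose $S$ with $\pi_S\notin\B$. For each lift $t$ of $\psi_S$, the operator $t-1$ is injective on $I$. It is also surjective, because an injective module over a domain is divisible. So $H^*(\gen t,I)=0$.

Let $M\leq P$ be the preimage of the cyclic group generated by the outer class of $\psi_S$. It acts on $\Si^m$. Every $F$-orbit of cells of $\Si$ contains a cell $c$ such that one of $\psi_S$ and $\ad(a)^{-1}\psi_S$ fixes $c$ and is the identity on its stabilizer in $F$. So every cell stabilizer of $M$ is conjugate to a group in which some lift of $\psi_S$ is central. The cohomology of these stabilizers with coefficients in $I$ vanishes, and therefore $H^*(M,I)=0$.

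As $S$ varies, the outer classes of the $\psi_S$ generate an abelian group, which is normalized by the stabilizer $P_\Si$. Thus $M$ is subnormal in $P_\Si$, and it preserves the orientation of $\Si$. It follows that the cohomology of $P_\Si$ vanishes, with coefficients in $I$ twisted by the orientation character. By Shapiro's lemma, $\Ext^*_{\C P}(Y,I)=\Ext^*_{\C P}(Y(\A,\B),I)$.

\emph{The good splittings contribute only in high degrees.} The normal subgroup $N=(\gamma_kF)^m$ of $P$ acts trivially on $Y(\A,\B)$. By \eqref{eq:sandwich}, $I$ is a vector space over $\D(N)$. So
\[ H^i(N,I)=\Hom_{\D(N)}(H_i(N,\D(N)),I), \]
which vanishes for $i<m$. By the Hochschild--Serre spectral sequence, the groups $\Ext^i_{\C P}(H_j(Y(\A,\B)),I)$ vanish for $i<m$. By Proposition~\ref{prop:good}, they vanish for $j<d(\A)+1$. The hypercohomology spectral sequence finishes the proof.
\end{proof}

\section{Good splittings}
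\label{section:good}

Here we prove Proposition~\ref{prop:good}. Most of the work is in the case $p=1$. There we compute the homology below a single frame, which is a question about finite trees, and then assemble the answers over the poset of frames.

\subsection{Finite trees}
Let $W$ be a finite set with $|W|\geq2$. A \emph{$W$-tree} is a finite tree whose vertex set contains $W$, and whose other vertices have valence at least three. Two points of $W$ \emph{see each other} if no point of $W$ lies strictly between them. As before, a branch is the closure of a component of the complement of $W$.

Let $G$ be a graph with vertex set $W$. A $W$-tree is \emph{$G$-admissible} if any two points adjacent in $G$ see each other. Let $T(W,G)$ be the complex spanned by the admissible trees, graded by the number of edges. The differential collapses edges, omitting the terms that identify two points of $W$ or are inadmissible.

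\begin{lem}\label{lem:local}
If $G$ is connected, then $T(W,G)$ starts in degree $2|W|-3$.
\end{lem}

\begin{proof}
This is clear for $|W|=2$. Otherwise, choose $x$ with $G-x$ connected. Let $W'=W\setminus\{x\}$, and let $N$ be the set of neighbors of $x$ in $G$. Let $G'$ be obtained from $G-x$ by joining all pairs of points of $N$.

In an admissible tree, $x$ is a leaf, since otherwise it would separate the endpoints of an edge of $G-x$. Removing it gives a $G'$-admissible tree $\Si$, together with the cell to which $x$ was attached. The possible cells are those of an open subtree $O_\Si$. If $|N|\geq2$, then $O_\Si$ is the component of $\Si\setminus W'$ whose closure contains $N$. If $N=\{y\}$, it is the union of $y$ and the components adjacent to $y$. Thus $T(W,G)$ is the total complex of $\bigoplus_\Si C_*(\Si,\Si\setminus O_\Si)$, shifted up by one.

The frontier of $O_\Si$ consists of those $z\in W'$ that see every point of $N\setminus\{z\}$, with $y$ excluded if $N=\{y\}$. Choose $z_0$ in $N$ if $|N|\geq2$, and adjacent to $y$ in $G'$ otherwise. Then $z_0$ is in the frontier for every $\Si$. The homology of $(\Si,\Si\setminus O_\Si)$ is concentrated in degree one, with a basis given by the paths $[z_0,z]$ to the other frontier points. So $T(W,G)$ is quasi-isomorphic to a complex spanned by such pairs $(\Si,z)$, where the degree of a pair is two more than that of $\Si$.

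Under a collapse of $\Si$, either $z$ stays in the frontier and $[z_0,z]$ is preserved, or some frontier point $z'$ comes to separate $z$ from $O_\Si$. In the second case $[z_0,z]$ maps to $[z_0,z']$, which is zero if $z'=z_0$. By admissibility, every path in $G'$ from $N$ to $z$ then passes through $z'$. Hence the distance in $G'$ from $N$ to $z$ defines a filtration. Its graded pieces are sums of complexes $T(W',G'_z)$ shifted up by two, where $G'_z$ is obtained from $G'$ by joining $z$ to all of $N\setminus\{z\}$. By induction these start in degree $2|W'|-3+2=2|W|-3$.
\end{proof}

\subsection{Hypertrees}
Suppose now that $\A=\{[\gen a]\}$, with corank $r\geq1$. A small frame all of whose branches have type $0$ is the same thing as a \emph{hypertree}. By this we mean an $F$-invariant family $\Th$ of finite subsets of $F/\gen a$, called \emph{blocks}, which have at least two elements, fall into finitely many orbits, and have a tree as their incidence graph. The blocks are the sets of pins of the branches. Finite hypertrees play a similar role in the work of McCullough--Miller \cite{mcm}; see also \cite{mm}.

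The group $F$ permutes the blocks freely. Let $c(\Th)$ be the number of orbits. Taking the Euler characteristic of the quotient gives
\begin{equation}\label{eq:euler}
\sum_{W\in F\backslash\Th}(|W|-1)=r.
\end{equation}
Write $\Th\leq\Th'$ if each block of $\Th$ lies in a block of $\Th'$. Since both incidence graphs are trees, each block of $\Th'$ is then a connected union of blocks of $\Th$, and these lie in distinct orbits. This defines a poset $\PP$ on which $c$ is strictly decreasing. Let $E_\Th$ be the complex spanned by the chains $\Th=\Th_0<\cdots<\Th_i$, in degree $i$, with differential given by the faces that retain $\Th_0$.

\begin{lem}\label{lem:assemble}
Let $\PP'\subset\PP$ be closed under passing to larger elements. Let $C$ be a complex with a basis labelled by elements of $\PP'$, such that each label occurring in the boundary of a basis element is less than or equal to the label of that element. Let $C_{\leq\Th}$ be the span of the elements with label at most $\Th$. Then $C$ is quasi-isomorphic to a complex with an increasing filtration whose $j$th graded piece is
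\[ \bigoplus_{\Th\in\PP',\ c(\Th)=j}C_{\leq\Th}\otimes E_\Th. \]
\end{lem}

\begin{proof}
Take the total complex of $\bigoplus_{\Th_0<\cdots<\Th_i}C_{\leq\Th_0}$, filtered by $c(\Th_0)$. Its augmentation to $C$ is a quasi-isomorphism, because the part corresponding to a basis element with label $\Th$ is the chain complex of the cone $\PP_{\geq\Th}$.
\end{proof}

\begin{lem}\label{lem:upper}
The complex $E_\Th$ starts in degree $c(\Th)-1$.
\end{lem}

\begin{proof}
We use induction on $c=c(\Th)$. Form a multigraph $\Omega$ whose vertices are the orbits of blocks of $\Th$. It has one edge for each orbit of pairs of blocks that intersect and lie in different orbits. It is connected, since $F$ is transitive on pins. Merging the pairs in one such orbit folds the incidence tree, and gives a hypertree with $c-1$ orbits of blocks. Repeating this, each forest in $\Omega$ determines an element of $\PP_{\geq\Th}$, the least one in which all of its pairs are merged.

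For a multigraph with $c$ vertices and $c'$ components, the complex spanned by the forests, graded by the number of edges, starts in degree $c-c'$. For finite multigraphs this follows from the shellability of matroid complexes \cite{bjorner}, and the general case follows by taking a direct limit. Let $C$ be this complex for $\Omega$, labelled by $\PP_{\geq\Th}$. It starts in degree $c-1$. The subcomplex $C_{\leq\Th'}$ is the forest complex of a subgraph with $c(\Th')$ components, so it starts in degree $c-c(\Th')$.

Apply Lemma~\ref{lem:assemble}. By induction, the terms with $\Th'>\Th$ form a subcomplex that starts in degree $c-1$. The quotient is $C_{\leq\Th}\otimes E_\Th=E_\Th$, and so it starts in degree $c-1$ as well.
\end{proof}

\subsection{Below a good frame}
Let $Y^0\subset Y(\A,\B)$ be the subcomplex spanned by the splittings all of whose branches have type $0$. We label each of them by its frame.

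\begin{lem}\label{lem:lower}
For a good hypertree $\Th$, the complex $Y^0_{\leq\Th}$ starts in degree $2r-c(\Th)$.
\end{lem}

\begin{proof}
A small splitting with frame at most $\Th$ is obtained by choosing a $W$-tree, the convex hull of $W$, for one block $W$ in each orbit. We will find connected graphs $G_W$ such that the splitting is good exactly when each of these trees is $G_W$-admissible. Then $Y^0_{\leq\Th}=\bigotimes T(W,G_W)$, and we conclude by Lemma~\ref{lem:local} and \eqref{eq:euler}.

Fix $W$. By \eqref{eq:euler}, its points have affinely independent classes in $V$, and we identify them with these classes. For $y\in W$ and $Z\subset W\setminus\{y\}$, let $\pi_{y,Z}$ be the idempotent that fixes $x-y$ for $x\in Z$, kills $x-y$ for the other $x\in W$, and kills the summands of $V$ belonging to the other orbits of blocks. Call $(y,Z)$ \emph{allowed} if $\pi_{y,Z}\in\B$. Since $\Th$ is good, the allowed $Z$ for a given $y$ form a Boolean algebra of subsets of $W\setminus\{y\}$. We call its minimal nonempty members the \emph{atoms at $y$}.

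A \emph{cut} of a $W$-tree is a pair $(y,Z)$, where $Z$ is the set of points of $W$ in one component of the complement of $y\in W$. The idempotent of a cut is the sum of the $\pi_\beta$ over the branches in this component. Conversely, $\pi_\beta$ is the product of the idempotents of the cuts at its pins that point toward it. So the splitting is good exactly when all cuts are allowed.

Join $x$ and $x'$ in $G_W$ unless there is an allowed $(z,Z)$ with $z\neq x,x'$ such that $Z$ contains exactly one of them. Choose an inner product on $V$ for which the elements of $\B$ are orthogonal projections. If $x$ and $x'$ are not joined, take such a pair $(z,Z)$ with $x\in Z$. Then $\pi_{z,Z}(x-x')=x-z$, so $z$ is strictly closer to each of $x$ and $x'$ than they are to each other. By induction on distance, $G_W$ is connected.

Suppose in addition that $x$ and $x'$ lie in one atom $Z_0$ at $y$. Then $\pi_{y,Z_0}$ fixes $x-x'$ and commutes with $\pi_{z,Z}$. So it fixes $x-z$, which means that $z\in Z_0$. The same induction shows that each atom spans a connected subgraph of $G_W$.

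If all cuts of a tree are allowed, it is admissible by the definition of $G_W$. Conversely, in an admissible tree no point $y$ separates an atom at $y$. So every cut is a union of atoms, and is allowed.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:good}}
First let $p=1$. The quotient $Y(\A,\B)/Y^0$ is filtered by sums of complexes $C_\Th$, as in the proof of Proposition~\ref{prop:relative}, and these are acyclic by Lemma~\ref{lem:frame}. Apply Lemma~\ref{lem:assemble} to $Y^0$ and the poset of good hypertrees. By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, each graded piece starts in degree
\[ (2r-c(\Th))+(c(\Th)-1)=2r-1, \]
as required.

Now let $p\geq2$. Call an orbit of branches \emph{loaded} if it contains the fixed point of some $a_i$ with $i\geq2$. Consider the sum of the positive numbers
\[ 2\rk F_w-2+\operatorname{val}(w) \]
over the vertices $w$ of the quotient graph that lie in loaded branches and are not the image of the pins. Collapsing an edge of a loaded branch that contains a pin strictly decreases this sum, and all other collapses preserve it. We filter $Y(\A,\B)$ by the sum.

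In the associated graded complex, the differential preserves the splitting $\Th$ obtained by collapsing every edge except those edges of loaded branches that contain a pin. Let $B\ni a$ be the stabilizer of a pin $v$ of $\Th$, of rank $r'+1$. To recover the original splitting from $\Th$, we choose a refinement inside each branch, a small splitting of $B$ relative to $\gen a$ (no choice if $r'=0$), and a $B$-map from the set of edges at $v$ to the set of pins $B/\gen a$. The differential also preserves this map.

Fix $\Th$ and the map. They determine the idempotents of the loaded branches, which we may assume lie in $\B$. The complementary idempotent then lies in $\B$, and its image is $H_1(B,\R)/\R a$. Let $\B'$ be the restriction of $\B$ to this image. The corresponding summand of the graded complex is $C_\Th\otimes Y'$. Here $Y'=\C$ if $r'=0$, and otherwise $Y'$ is the complex of splittings of $B$ that are good for $\B'$. By the case $p=1$, the complex $Y'$ starts in degree $2r'-1$.

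By Lemma~\ref{lem:frame}, we may assume that $\Th$ has $p-1$ orbits of branches, all of type $1$. Then $r=r'+\sum(m_\beta-1)$, and the summand starts in degree
\[ 2r'-1+\sum(2m_\beta-1)=2r+p-2. \]
This proves Proposition~\ref{prop:good}. \qed

\section{The top dimension}
\label{section:top}

To finish, we combine Theorem~\ref{thm:vanishing} with the dimension theorem of \cite{bbm} and an $\ell^2$ version of the Euler characteristic argument of Smillie--Vogtmann.

\begin{thm}\label{thm:top}
Let $n\geq3$, $k\geq1$ and $m\geq0$, and let $\Ga_k(F_n,m)\leq\La\leq\Ga_1(F_n,m)$. Then $\bt_j(\La)$ is infinite for $j=2n-4+m$, and zero otherwise.
\end{thm}

\begin{proof}
The group $\Ga_1=\Ga_1(F_n,m)$ is an extension of $\T_n$ by $(F_n)^m$. By \cite{bbm}, it has cohomological dimension at most $2n-4+m$. This gives the vanishing above that dimension. The vanishing below it follows from Theorem~\ref{thm:vanishing} and Lemma~\ref{lem:rules}(3). It remains to show that some $\ell^2$-Betti number of $\La$ is infinite.

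Suppose that $N$ is normal in $G$, that $G/N$ has a finite classifying space, and that $\sum_j\bt_j(N)<\infty$. The Hochschild--Serre spectral sequence with coefficients in $\U(G)$, together with additivity of dimension, shows that $\sum_j\bt_j(G)<\infty$ and that
\begin{equation}\label{eq:chi}
\sum_j(-1)^j\bt_j(G)=\chi(G/N)\sum_j(-1)^j\bt_j(N).
\end{equation}
Finiteness of the sum also passes from $N$ to $G$ if $G/N$ is finite.

Assume that $\sum_j\bt_j(\La)<\infty$. Since $\Ga_1/\Ga_k(F_n,m)$ is finitely generated and nilpotent, there is a subnormal series from $\La$ to $\Ga_1$ with cyclic quotients. So $\sum_j\bt_j(\Ga_1)<\infty$. Let $Q$ be a torsion-free subgroup of finite index in $\gl_n(\Z)=\Ga(F_n,m)/\Ga_1$, and let $G$ be its preimage. The group $Q$ has a finite classifying space \cite{bs}, and $\chi(Q)=0$ \cite{harder}. The group $G$ also has a finite classifying space \cite{cv}, so \eqref{eq:chi} gives $\chi(G)=0$. But
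\[ \chi(G)=[\gl_n(\Z):Q]\,(1-n)^m\,\chi(\out(F_n)), \]
which is nonzero by \cite{bv}. This is a contradiction.
\end{proof}

\appendix

\section*{Appendix: Proof of Proposition~\ref{prop:ffs}}

Br\"uck--Gupta proved that the poset in question is $(h-2)$-connected, and asked for its homotopy type \cite{bg}; see \cite{brueck} for evidence toward the bound that we need, and \cite{bmp} for an analogue for $\aut(F_n)$. We only require a homological statement. It is a version for marked graphs of Willwacher's vanishing theorem for the commutative graph complex \cite{willwacher}. The removal of cut vertices below follows an idea of Conant--Gerlits--Vogtmann \cite{cgv}, which is also used in \cite{brueck}.

\begin{proof}[Proof of Proposition~\ref{prop:ffs}]
By Theorem~\ref{thm:bg}, the $j$th reduced homology group of the poset is $H_{j+2}(C^\circ(h,0))$. By Lemma~\ref{lem:leg}, it is enough to show that $C^\circ(h,1)$ starts in degree $2h-1$ for all $h\geq1$.

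For $h=1$ there is one generator, of degree one. Let $h\geq2$. By induction and Lemma~\ref{lem:leg}, $C^\circ(h',m)$ starts in degree $2h'-2+m$ for $1\leq h'<h$ and $m\geq1$. Together with Lemma~\ref{lem:pieces}, this shows that
\begin{equation}\label{eq:hairy}
C^\circ(h',m)\text{ starts in degree }2h'-3+m\quad\text{for }0\leq h'<h,\ m\geq1,
\end{equation}
whenever it is defined.

We pass to quotient graphs, so that a generator of $C^\circ(h,1)$ is a marked graph with one leaf. The \emph{root} is the vertex adjacent to the leaf. The \emph{lobes} are the components of the complement of the root, other than the one containing the leaf. Collapsing an edge does not decrease the number of lobes. So the graphs with at least two lobes span a subcomplex.

We claim that this subcomplex is acyclic. Filter it by the number of nonseparating edges. The graded complex has one summand for each graph with at least two lobes and no separating inner edges, spanned by its refinements by separating edges. All of these refinements have at least two lobes. The summand is a shift of the augmented chain complex of a flag complex. The vertices of this complex are the possible new separating edges, viewed as partitions of the half-edges at a vertex, and its simplices are the compatible families. At the root, the half-edges of any one lobe must stay on one side. So the partition that splits off one chosen lobe is compatible with all others. The flag complex is therefore a cone, which proves the claim.

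The quotient is spanned by the graphs with one lobe. These have no loop at the root, since $h\geq2$. Filter by the number $m\geq2$ of inner edges at the root, which increases when one of them is collapsed. The graded pieces are sums of copies of $C^\circ(h-m+1,m)$, shifted up by $m$. By \eqref{eq:hairy}, they start in degree
\[ 2(h-m+1)-3+m+m=2h-1. \qedhere \]
\end{proof}

\end{document}
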